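\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}\def\cL{{\mathcal L}}\def\cN{{\mathcal N}}
\def\rd{{\rm d}}\def\re{{\rm e}}\def\ri{{\rm i}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\eps{\varepsilon}

\title{Flat edge bands for junctions of two-dimensional crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the edge states of periodic Schr\"odinger operators in the plane must propagate. We prove that the spectrum is purely absolutely continuous for every half-crystal, dislocation and twin boundary, and we give necessary conditions for a junction of two different crystals to have an eigenvalue. We then show that such eigenvalues exist: we construct a smooth junction of two exactly periodic crystals, without magnetic field, which has an exactly flat edge band in their common gap.
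\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

When a crystal is cut, or glued to another one, branches of edge states may appear in its spectral gaps. In~\cite{Gon}, Gontier computes the spectral flow of these branches at a junction as the difference of two bulk indices. The spectral flow does not see a constant branch. Such a \emph{flat band} is an eigenvalue of the two-dimensional operator, and its states never move along the edge. This paper is about whether flat bands exist.

A fully periodic Schr\"odinger operator has none, by Thomas' theorem~\cite{Tho}. For operators which are periodic only along an interface, whose scattering theory goes back to Davies and Simon~\cite{DS}, this is a long-standing question (see~\cite{Kuc,HR}). Filonov and Klopp~\cite{FK} proved absolute continuity for potentials decaying superexponentially away from the interface. The closest earlier work is by Hoang and Radosz~\cite{HR}, who excluded bound states for a line defect in a planar photonic crystal, with the same medium on both sides. On the other hand, Fefferman and Weinstein~\cite{FW} obtained exponentially narrow edge bands for continuous graphene, which they do not expect to be exactly flat.

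\medskip

Let us describe our setting. A \emph{crystal} is a potential $V_c\in L^\infty(\R^2,\R)$ which is $2\pi$-periodic in $y$ and $a_c$-periodic in $x$, for some $a_c>0$. Up to scaling, this covers all rational edges of square and hexagonal materials. A \emph{junction} between two crystals $V_L$ and $V_R$ is an operator
\[
H:=-\Delta+V\quad\text{acting on}\quad L^2(\R^2),
\]
where $V\in L^\infty(\R^2,\R)$ is $2\pi$-periodic in $y$ and, for some $X>0$, equals $V_L$ for $x<-X$ and $V_R$ for $x>X$. Its Bloch fibres are
\[
H(k):=-\partial_x^2+(-\ri\partial_y+k)^2+V\quad\text{acting on}\quad L^2(\Omega),\qquad \Omega:=\R\times(\R/2\pi\Z).
\]

For $E\in\R$, the \emph{Fermi curve} $F_c(E)$ is the set of $(\xi,k)\in\C^2$ for which $(-\Delta+V_c-E)\psi=0$ has a non-zero solution $\psi=\re^{\ri(\xi x+ky)}u$, where $u$ has the periods of $V_c$. We write $F_c(E)^\dagger$ for its image under $\xi\mapsto-\xi$. The curve is \emph{symmetric} if $F_c(E)^\dagger=F_c(E)$. It is \emph{pointlike} if $F_c(E)\cap\R^2$ is non-empty and discrete, as happens at a Dirac energy. It is never pointlike when $E$ lies in a gap.

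\begin{theorem}[Obstructions to flat bands]\label{th:main}
A junction has no singular continuous spectrum. If $E$ is an eigenvalue of a junction, then
\begin{itemize}
\item[(i)] $F_L(E)$ is different from both $F_R(E)$ and $F_R(E)^\dagger$;
\item[(ii)] each of the curves $F_L(E)$, $F_R(E)$ is symmetric or pointlike.
\end{itemize}
\end{theorem}

These conditions do not involve the potential in the strip $|x|<X$. In particular, Thomas' theorem extends to all edges made of a single material.

\begin{corollary}\label{cor}
Let $V_R$ be any crystal.
\begin{itemize}
\item[(a)] On the half-plane $x>0$, with Dirichlet or Neumann boundary conditions, $-\Delta+V$ is purely absolutely continuous for every bounded real $V$ which is $2\pi$-periodic in $y$ and equals $V_R$ for large $x$.
\item[(b)] If $V_L(x,y)=V_R(\pm x+x_0,\pm y+y_0)$, with any signs, then every junction of $V_L$ and $V_R$ is purely absolutely continuous.
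\item[(c)] If $V_R$ is smooth and $\sum_{q\ne0}|\widehat{V_R}(q)|^2q_1q_2/|q|^2\neq0$, then no junction of $V_R$ with any crystal has an eigenvalue in a gap of $-\Delta+V_R$.
\end{itemize}
\end{corollary}

Our second result shows that Thomas' theorem fails for two materials.

\begin{theorem}[A junction with a flat band]\label{th:flat}
There are two smooth crystals, with $0\notin\sigma(-\Delta+V_L)\cup\sigma(-\Delta+V_R)$, and a junction between them with a smooth potential, such that
\[
\boxed{\ \forall k\in\R,\qquad \operatorname{Ker}H(k)\neq\{0\}.\ }
\]
In particular, $0$ is an eigenvalue of $H$ of infinite multiplicity.
\end{theorem}

As in~\cite{HR}, the proof of Theorem~\ref{th:main} continues the bulk Green operators to large complex $k$. On the way, some decaying modes become growing ones. This is harmless if the same modes are exchanged on both sides, but otherwise Thomas' argument breaks down. We describe the monodromy group of the modes, and use it to choose a path along which the two sides match. Theorem~\ref{th:flat} comes from the polar duality of convex surfaces. It gives some potentials a hidden skew-symmetry, which forces one eigenvalue in a cluster of odd size to vanish.

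\subsection*{Plan of the paper}
Section~\ref{sec:first} contains basic facts on Fermi curves and Green operators. We prove Theorem~\ref{th:main} and Corollary~\ref{cor} in Section~\ref{sec:mono}. The hidden symmetry is described in Section~\ref{sec:sym}, and Theorem~\ref{th:flat} is proved in Section~\ref{sec:flat}.

\subsection*{Notation of the paper}
The index $c$ stands for $L$ or $R$. We set $b_c:=2\pi/a_c$, $\Omega_X:=\Omega\cap\{|x|<X\}$ and $z:=x+\ri y$. The mean of a periodic function $f$ is $\langle f\rangle$, and $\check f(x,y):=f(x,-y)$. The dot product on $\C^3$ is bilinear.

\section{First facts on Fermi curves and Green operators}\label{sec:first}

\subsection{The roots}
Fix a crystal and an energy, and drop the index $c$. On the torus of periods, let
\[
P(\xi,k):=(-\ri\partial_x+\xi)^2+(-\ri\partial_y+k)^2+U,\qquad U:=V-E.
\]
A \emph{root} at $k$ is a point $\xi\in\C/b\Z$ where $P(\xi,k)$ is not invertible. Its \emph{height} is $\Im\xi$. Locally, the roots are the zeros of the determinant of a finite Schur complement. This function is holomorphic in all parameters, and defines their multiplicities. The next lemma is classical, see~\cite{FKT}.

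\begin{lemma}\label{lem:roots}
Let $\cN:=\frac12(\Z+\ri b\Z)$. There is $C$ such that each root lies in one of the discs
\[
D_{s,n}(k):=\Big\{|\xi-\ri s(k+n)|\le \frac{C}{1+|k+n|}\Big\}\subset\C/b\Z,\qquad s=\pm,\quad n\in\Z.
\]
If $\operatorname{dist}(k,\cN)\ge\delta$ and $|k+n|$ is large enough, depending on $\delta$, then $D_{s,n}(k)$ meets no other disc and contains exactly one root, which is simple. Outside a closed countable set $B\supset\cN$ all roots are simple, and they form a covering of $\C\setminus B$.
\end{lemma}

\begin{proof}
For $U=0$, the operator is diagonal in the Fourier basis, with entries
\begin{equation}\label{eq:symbol}
\big(\xi+bm-\ri(k+n)\big)\big(\xi+bm+\ri(k+n)\big),\qquad m,n\in\Z.
\end{equation}
The larger factor has modulus at least $\max(|k+n|,|\xi+bm|)$. At a root, some entry has modulus at most $\|U\|_\infty$. This gives the first claim.

Two centres are at distance at least $\min(1,2\delta)$. The discs whose radius is not small have bounded height, and exist only for bounded $\Im k$. So $D_{s,n}$ is isolated for large $|k+n|$, and deforming $U$ to $0$ shows that it contains one root.

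Near any $k\notin\cN$, the remaining roots are the zeros of a monic polynomial in $\re^{\ri a\xi}$ with holomorphic coefficients. No such polynomial has identically vanishing discriminant, because $\C\setminus\cN$ is connected and all roots are simple when $\Re k=\frac14$ and $\Im k$ is large.
\end{proof}

Since $V$ is real, $F(E)$ is invariant under $(\xi,k)\mapsto\pm(\bar\xi,\bar k)$. It is also $1$-periodic in $k$. In particular, a simple real root stays real under small real changes of $(k,E)$.

\subsection{Green operators with prescribed modes}
We use contour deformations as in~\cite{Ger,HR}. For compactly supported $f\in L^2(\Omega)$, the function
\[
g(\xi):=\re^{\ri\xi x}P(\xi,k)^{-1}\sum_{j\in\Z}\re^{-\ri\xi(x+ja)}f(x+ja,y)
\]
is meromorphic and $b$-periodic in $\xi$. Let $S$ be a set of roots which differs by finitely many elements from the set of roots of positive height. If no root has height $\eta$, we set
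\[
G(k,S)f:=\frac1b\int_{\ri\eta}^{\ri\eta+b}g\,\rd\xi+\frac{2\pi\ri}{b}\Big(\sum_{\xi\in S,\ \Im\xi<\eta}-\sum_{\xi\notin S,\ \Im\xi>\eta}\Big)\operatorname{Res}_\xi g .
\]
This function is independent of $\eta$. It belongs to $H^2_{\rm loc}(\Omega)$ and solves the bulk equation with source $f$. It is holomorphic in $(k,E)$ when $S$ is followed by continuity.

We now consider a junction, and a set $S=S_L\sqcup S_R$. Let $\chi(x)$ be smooth, equal to $1$ for $x<-X$ and to $0$ for $x>X$. On $L^2(\Omega_X)$, the operator $Q:=\chi G_L+(1-\chi)G_R$ satisfies $(H(k)-E)Q=1+K$, where
\[
K:=\chi(V-V_L)G_L+(1-\chi)(V-V_R)G_R-(2\chi'\partial_x+\chi'')(G_L-G_R)
\]
is a compact operator on $L^2(\Omega_X)$.

For real $(k,E)$, we call $S$ \emph{physical} if the real roots are simple, and $S$ contains all roots of positive height and none of negative height.

Let $k=k_0+\ri t$, with $k_0\in\R\setminus\frac12\Z$ and $t$ large. Lemma~\ref{lem:roots} then labels the roots of the crystal $c$ by
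\[
\cA_c:=\{(c,s,n):\ s=\pm,\ n\in\Z\},\qquad\text{and we set}\quad \cA:=\cA_L\sqcup\cA_R .
\]
We call $S_c$ \emph{signed} if $S_c=\{(c,s_n,n),\ n\in\Z\}$ for some signs $s_n$, equal to the sign of $n$ for large $|n|$. We call $S$ \emph{matched} if $S_L$ and $S_R$ are signed with the same signs.

\begin{lemma}\label{lem:K}
{\rm (a)} If $S$ is physical and $1+K$ is invertible, then $E$ is not an eigenvalue of $H(k)$.

{\rm (b)} For a fixed matched set of labels $S$, we have $\|K(k_0+\ri t,S)\|=O(1/t)$.
\end{lemma}

\begin{proof}
(a) Taking $\eta$ small, of either sign, shows that the $H^2$ norms of $Qf$ on strips of unit width are bounded. If $u$ is an eigenfunction, Green's identity therefore gives $\langle u,(1+K)f\rangle=0$ for all $f$. So $u=0$ on $\Omega_X$, and $u=0$ by unique continuation.

(b) Take $\eta=0$, and write the residues as integrals on circles of small fixed radius around the points $\ri s(k+n)$. On this contour $\Im\xi$ is bounded, and all factors in~\eqref{eq:symbol} are bounded away from zero. Hence the free operator $P_0$ satisfies $\|P_0^{-1}\|=O(1/t)$ and $\|(-\ri\partial_x+\xi)P_0^{-1}\|=O(1)$. By the Neumann series, $G_c$ and $\partial_x(G_c-G^0)$ are $O(1/t)$ on $L^2(\Omega_X)$, where $G^0$ is the same integral with $U=0$. On the mode $\re^{\ri ny}$, the kernel of $G^0$ is $\re^{-s_n(k+n)|x-x'|}/(2s_n(k+n))$. It is the same for both crystals, so it cancels in $G_L-G_R$.
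\end{proof}

\subsection{Absence of singular continuous spectrum}\label{ssec:sc}
Let $(k,E)\in\R^2$ be a point where all real roots are simple. Nearby, for real $k$ and $\Im E>0$, the bulk resolvents are the operators $G_c$ of one physical set. The resolvent of $H(k)$ is then $Q(1+K)^{-1}$ on $L^2(\Omega_X)$. As $K\to0$ when $E\to\ri\infty$, the analytic Fredholm theorem shows that this expression continues across the real axis, outside the zeros of a non-zero analytic function of $(k,E)$. By Lemma~\ref{lem:roots}, the points with a multiple real root also lie locally in the zero set of a non-zero discriminant.

Letting $X\to\infty$, we obtain a countable union $Z\subset\R^2$ of such zero sets, such that the singular spectral measure of $H(k)$ is carried by $\{E:(k,E)\in Z\}$. If $\Phi(k,E)=0$ and $\Phi(\cdot,E)\not\equiv0$, the implicit function theorem applies to the real or imaginary part of some $\partial_k^j\Phi$. So $Z$ is covered by countably many lines $E=E_j$ and smooth graphs $k=f_j(E)$.

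Let $M$ be a Borel null set containing no $E_j$. The sets $f_j(M)$ are null, so $1_M(H(k))=0$ for almost all $k$, and $1_M(H)=0$. This proves the first claim of Theorem~\ref{th:main}.

\section{Monodromy of Fermi curves}\label{sec:mono}

\subsection{The monodromy group}
Fix $E\in\R$. Let $B$ be the union of the exceptional sets of the two crystals, chosen invariant under $k\mapsto k+1$ and $k\mapsto\pm\bar k$. Fix $k_0\in(0,1)$ such that the line $k_0+\ri\R$ avoids $B$. This excludes only countably many values. Continuing the labels down this line, we identify the roots at $k_0$ with $\cA$. For a label $\alpha=(c,s,n)$, we write
\[
n(\alpha):=n,\qquad T\alpha:=(c,s,n+1),\qquad \bar\alpha:=(c,-s,n).
\]

Let $\cG$ be the group of permutations of $\cA$ induced by the loops in $\C\setminus B$. Along a given loop, the discs with large $|n|$ stay isolated. So \emph{each element of $\cG$ has finite support}.

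\begin{lemma}\label{lem:reduction}
Assume that, for each such $k_0$, there are a physical set $S$ and $g\in\cG$ such that $gS$ is matched. Then $E$ is not an eigenvalue of $H$.
\end{lemma}

\begin{proof}
Continue $1+K$ along the loop, then up the line. It becomes invertible by Lemma~\ref{lem:K}(b). By the analytic Fredholm theorem, it is invertible in a punctured neighbourhood of the starting point $k_0$. By Lemma~\ref{lem:K}(a), $E$ is an eigenvalue of $H(k)$ for only countably many $k$.
\end{proof}

The symmetries of the Fermi curves give three permutations which normalise $\cG$. The maps $k\mapsto k+1$ and $(\xi,k)\mapsto(-\bar\xi,-\bar k)$, followed by a horizontal path at large $\Im k$ away from both lattices $\cN$, give $T$ and $(c,s,n)\mapsto(c,-s,-n)$. The map $\xi\mapsto\bar\xi$ at $k_0$ gives an involution $\iota$ which reverses heights, and $\iota\alpha=\bar\alpha$ for large $|n(\alpha)|$.

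Consider an equivalence relation invariant under these three maps. By shifting to large $n$, we see that it is invariant under $\alpha\mapsto\bar\alpha$, hence under $n\mapsto-n$. In addition,
\begin{equation}\label{eq:finite}
\text{the function $n(\cdot)$ is constant on each finite class.}
\end{equation}
Indeed, if $(c,s,n)$ is equivalent to $(c',s',n+m)$, it is also equivalent to $(c',s',n-m)$, so its class is invariant under $T^{2m}$. This applies to the orbits of $\cG$. The orbits in $\cA_c$ are therefore either all infinite, or all contained in pairs $\{\alpha,\bar\alpha\}$.

\begin{definition}
The crystal $c$ is \emph{paired} if $\alpha\mapsto\bar\alpha$ commutes with $\cG$ on $\cA_c$. The two crystals are \emph{linked} if, for some $\epsilon=\pm1$, the map $(R,s,n)\mapsto(L,\epsilon s,n)$ commutes with $\cG$.
\end{definition}

\begin{lemma}\label{lem:Liouville}
If $\pi:(c,s,n)\mapsto(c',\epsilon s,n)$ commutes with $\cG$, then $\Im\xi_{\pi\alpha}=\epsilon\Im\xi_\alpha$ for all $\alpha\in\cA_c$. In particular, a paired crystal has a symmetric Fermi curve.
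\end{lemma}

\begin{proof}
The function $m(k):=\sup_\alpha|\Im\xi_{\pi\alpha}(k)-\epsilon\Im\xi_\alpha(k)|$ is single-valued on $\C\setminus B$. It is $1$-periodic, since $\pi$ commutes with $T$. It is continuous and subharmonic, since its terms tend to zero locally uniformly as $|n|\to\infty$.

Suppose that $\Re k$ stays in an interval of length $1/8$ along a path. The discs of Lemma~\ref{lem:roots} then avoid a family of horizontal circles with bounded spacing. So every height changes by at most a fixed constant. Any $k\notin B$ with $|\Re k-k_0|\le1$ is reached from $k_0$ by twenty such paths in $\C\setminus B$. Thus $m$ is bounded.

The closed countable set $B$ is removable, so $m$ is constant by Liouville's theorem. As $m(k_0+\ri t)=O(1/t)$, we get $m=0$. For a paired crystal, $\xi_\alpha+\xi_{\bar\alpha}$ is then a real constant, and it vanishes in the limit $t\to\infty$.
\end{proof}

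\begin{lemma}\label{lem:Alt}
Assume that $c$ is not paired, and let $O\subset\cA_c$ be an orbit. Then $O$ is infinite, and every even permutation of $O$ with finite support is induced by some $g\in\cG$ fixing $\cA_c\setminus O$. If the crystals are not linked, $g$ can be chosen to fix $\cA\setminus O$.
\end{lemma}

\begin{proof}
A crystal with finite orbits is paired, so $O$ is infinite. Let $\cA_\infty$ be the union of the infinite orbits, and let $\cG_\alpha$ be the stabiliser of $\alpha$.

An infinite orbit contains two labels with the same $(c,s)$, so it is invariant under some $T^p$, $p\geq1$. For each $\beta\in\cA_\infty$, there are therefore elements of $\cG$ sending $\beta$ to $T^{\pm p}\beta$. As $T$ normalises $\cG$, their supports can be taken in $\{|n-n(\beta)|\le r\}$, with $r$ independent of $\beta$. Using them repeatedly to push $\beta$ away from $\alpha$, we find that
\begin{equation}\label{eq:far}
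|n(\alpha)-n(\beta)|>r\quad\Longrightarrow\quad \cG_\alpha\beta\ \text{is infinite}.
\end{equation}
On $\cA_\infty$, write $\alpha\approx\beta$ if $\sup_{g\in\cG}|n(g\alpha)-n(g\beta)|<\infty$. This equivalence relation is invariant under $\cG$ and under the three maps above. By~\eqref{eq:far}, its classes are finite, and $\cG_\alpha\beta$ is infinite whenever $\alpha\not\approx\beta$. By~\eqref{eq:finite}, $n$ is constant on each class.

Let $\alpha\in O$. We have $\alpha\not\approx\bar\alpha$, since otherwise $c$ would be paired. If $\alpha$ is equivalent to a label of the other crystal, the classes are the sets $\{(R,s,n),(L,\epsilon s,n)\}$, and the crystals are linked. Set $\cA':=\cA_c$ in the linked case, and $\cA':=\cA_\infty$ otherwise. Then all orbits of $\cG_\alpha$ in $\cA'\setminus\{\alpha\}$ are infinite.

We use Neumann's separation lemma~\cite{DM}: if a group acts with only infinite orbits, any finite set can be moved off any other finite set. Let $g\in\cG$ with $g\alpha\ne\alpha$. There is then $h\in\cG_\alpha$ such that the supports in $\cA'$ of $g$ and $g':=hgh^{-1}$ meet only at $\alpha$. On $\cA'$, the commutator $gg'g^{-1}g'^{-1}$ is a $3$-cycle on $\{\alpha,g\alpha,g'\alpha\}$. It is trivial on the finite orbits, which have at most two points. So any two points of $O$ lie in such a $3$-cycle, and these cycles generate the alternating group of $O$.
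\end{proof}

\subsection{Moving physical sets}
Let $S_\infty$ be the signed set with $s_n=+$ exactly for $n\ge0$. For an orbit $O$, the \emph{charge}
\[
q_O(S):=\sum_{\alpha\in O}\big(1_S(\alpha)-1_{S_\infty}(\alpha)\big)
\]
is invariant under $\cG$.

\begin{lemma}\label{lem:signed}
Each crystal has a physical set $S_c$ such that $gS_c$ is signed for some $g\in\cG$. If $F_c(E)$ is neither symmetric nor pointlike, then $c$ is not paired, and all its orbits satisfy $\bar O=O$ and $q_O(S_c)=0$.
\end{lemma}

\begin{proof}
If $c$ is paired, the two roots of each pair have opposite heights, so there is a signed physical set. Assume now that $c$ is not paired. Then $\iota O=\bar O$ for all orbits. We count labels in a large window $\{|n|\le M\}$, which is invariant under $\iota$.

If $\bar O=O$, the window contains an even number of labels of $O$, with as many positive heights as negative ones. We put half of the real roots of $O$ in $S_c$. Then $q_O(S_c)=0$, as for any signed set.

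If $\bar O\neq O$, then $O$ has no real root, and $q_O(S_c)+q_{\bar O}(S_c)=0$. In other words, $S_c\cap\bar O$ has the same charge as $\{\bar\alpha:\alpha\in O\setminus S_c\}$. By Lemma~\ref{lem:Alt}, sets with equal charges can be moved to one another, one orbit at a time. This proves the first claim.

If $F_c(E)$ is not symmetric, $c$ is not paired by Lemma~\ref{lem:Liouville}. Suppose that $\bar O\ne O$ for one orbit, hence for all of them. We show that $F_c(E)$ is pointlike. No component of the covering is invariant under complex conjugation, so there is no real root over $\R\setminus B$. The real-analytic set $F_c(E)\cap\R^2$ is thus countable, hence discrete.

If it were empty, the roots of positive height could be followed from $k_0$ to $k_0+1$ near the real axis. This would give $T^pS_c\in\cG S_c$ for all $p$. Let $O$ be the orbit of $(c,+,0)$, let $q:=q_O-q_{\bar O}$, and let $p\ge1$ be minimal with $T^pO\in\{O,\bar O\}$. Then
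\[
q(S_c)=q(T^pS_c)=\pm q(S_c)+q(T^pS_\infty)=\pm q(S_c)-2 .
\]
This is impossible, because $q(S_c)=2q_O(S_c)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume first that the crystals are linked by a map $\pi$. Take $S_R$ and $g$ from Lemma~\ref{lem:signed}. Set $S_L:=\pi S_R$ if $\epsilon=1$, and $S_L:=\cA_L\setminus\pi S_R$ if $\epsilon=-1$. Then $S$ is physical by Lemma~\ref{lem:Liouville}, and $gS$ is matched. This covers the case where (i) fails, since $\xi\mapsto\pm\xi$ is then a link.

Assume now that the crystals are not linked and that (ii) fails, say for $R$. Take both physical sets from Lemma~\ref{lem:signed}, and move $S_L$ to a signed set. The charges on $\cA_R$ are still zero. By Lemma~\ref{lem:Alt}, we can move the right set to the same signs while fixing $\cA_L$. In both cases, Lemma~\ref{lem:reduction} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
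In (b), $F_L(E)$ equals $F_R(E)$ or $F_R(E)^\dagger$ for all $E$. The operators in (a) are the odd and even parts of the junction with potential $V(|x|,y)$, so (a) follows from (b).

For (c), we show that $F_R(E)$ is never symmetric. Let $k=\frac14+\ri t$, let $p=(\xi,k)$ where $\xi=\ri sk+O(1/t)$ is a root, and set $\lambda_s:=p\cdot p+\langle V_R\rangle-E$. For $q\neq0$ in the reciprocal lattice, $d_q:=\lambda_s+2p\cdot q+|q|^2$ satisfies $|d_q|\ge t/C$. The Schur complement on the constants gives
\[
\lambda_s=\sum_q\frac{|\widehat{V_R}(q)|^2}{d_q}-\sum_{q+q'+q''=0}\frac{\widehat{V_R}(q)\widehat{V_R}(q')\widehat{V_R}(q'')}{d_q\,d_{-q''}}+O(t^{-3}),
\]
where all indices are non-zero. We expand in $1/t$, using the rapid decay of $\widehat{V_R}$. The leading term of the first sum cancels under $q\mapsto-q$, and that of the second cancels under permutations of $(q,q',q'')$. Hence
\[
\lambda_s=-\frac1{4k^2}\sum_{q\ne0}|\widehat{V_R}(q)|^2\frac{(q_2-\ri sq_1)^2}{|q|^2}+O(t^{-3}).
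\]
A symmetric curve has $\lambda_+=\lambda_-$, which contradicts the assumption.
\end{proof}

\section{A hidden skew-symmetry}\label{sec:sym}

The local ingredients of this section are the Lelieuvre formulas and the Moutard transformation of classical surface theory~\cite{Dar}. We prove the identities that we need.

\subsection{Lelieuvre pairs}
A \emph{pair} on a domain of $\R^2$ consists of two smooth maps $N,r$ with values in $\R^3$, such that
\[
r_x=N\times N_y,\qquad r_y=-N\times N_x,\qquad \tau:=N\cdot r>0 .
\]
This notion is invariant under holomorphic changes of variables. From $r_{xy}=r_{yx}$ we get $N\times\Delta N=0$. So $\Delta N=VN$ for a smooth real function $V$, the \emph{potential} of the pair.

The \emph{dual} of the pair is $(N^*,r^*):=(r/\tau,N/\tau)$. It is again a pair. Indeed $\rd\tau=r\cdot\rd N$, so that
\[
N^*\times N^*_y=-\tau^{-2}\,r\times(N\times N_x)=r^*_x,
\]
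and similarly for $r^*_y$. We denote its potential by $V^*$. Since $N^*\cdot\rd N=\rd\tau/\tau$ is closed, we have
\begin{equation}\label{eq:NN}
N^*\cdot N=1,\qquad N^*_x\cdot N_y=N^*_y\cdot N_x .
\end{equation}

\begin{lemma}\label{lem:Moutard}
Let $u$ and $\theta$ be smooth, with $\theta_y=Nu_x-N_xu$, and set $\phi:=\theta_x+Nu_y-N_yu$. Then
\[
\phi_y=N\,(\Delta-V)u,\qquad (\Delta-V^*)(N^*\cdot\theta)=2N^*_x\cdot\phi+N^*\cdot\phi_x .
\]
\end{lemma}

\begin{proof}
The first identity is immediate. We also have $\Delta\theta=\phi_x+2(N_yu_x-N_xu_y)$. The left-hand side of the second identity equals $2N^*_x\cdot\theta_x+2N^*_y\cdot\theta_y+N^*\cdot\Delta\theta$. It exceeds the right-hand side by
\[
2u_x(N^*\cdot N)_y-2u_y(N^*\cdot N)_x+2u\,(N^*_x\cdot N_y-N^*_y\cdot N_x),
\]
which vanishes by~\eqref{eq:NN}.
\end{proof}

If $\Delta u=Vu$ on a disc, we can choose $\theta$ so that $\phi=0$. The function $N^*\cdot\theta$ then solves the dual equation. We call it a \emph{conjugate} of $u$. It is unique up to a combination of the components of $N^*$.

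\subsection{Self-dual pairs}
Let $A$ be an orthogonal reflection of $\R^3$. If $(N,r)$ is a pair, so is $(A\check N,A\check r)$. A pair on $\R^2$ is \emph{self-dual} if $(A\check N,A\check r)=(N^*,r^*)$. In this case $V^*=\check V$.

Assume in addition that $N(x,y+L)=\re^{\kappa L}N(x,y)$ with $\kappa>0$, and that $\re^{-\kappa y}N$ is bounded together with its derivatives. We define
\[
\theta(x,y):=\int_{-\infty}^y(Nu_x-N_xu)(x,y')\,\rd y',\qquad (\cC u)(x,y):=(N^*\cdot\theta)(x,-y).
\]
The operator $\cC$ maps $H^1$ functions with quasi-momentum $k$ in $y$ boundedly to $L^2$ functions with quasi-momentum $-k$.

\begin{lemma}\label{lem:skew}
For each $u\in H^2$ with real quasi-momentum $k$ in $y$, we have
\[
\boxed{\ \int_{\R\times(0,L)}\big[(-\Delta+V)u\big]\,\cC u=0 .\ }
\]
The same holds on a period cell if $N$ and $u$ are periodic in $x$.
\end{lemma}

\begin{proof}
By density, we may take $u$ smooth, and compactly supported in $x$ in the first case. Let $I:=\int[(\Delta-V)u]\,\cC u$. All integrands below are periodic in $y$. Integrating by parts, changing $y$ into $-y$, and using Lemma~\ref{lem:Moutard}, we get
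\[
I=\int\check u\,(\Delta-V^*)(N^*\cdot\theta)=\int\phi\cdot(N^*_x\check u-N^*\check u_x).
\]
Since $N^*=A\check N$, the last bracket equals $A\,\partial_y\check\theta$. Hence
\[
I=-\int\phi_y\cdot A\check\theta=-\int[(\Delta-V)u]\;AN\cdot\check\theta=-I .\qedhere
\]
\end{proof}

\section{A junction with a flat band}\label{sec:flat}

We first build a self-dual crystal whose only states at zero energy are two Dirac points. We then open a gap in two different ways, keeping self-duality. The period in $y$ can be rescaled to $2\pi$ at the end.

\subsection{The tetrahedral crystal}
Let $\Lambda\subset\C$ be the hexagonal lattice generated by $\ri$ and $(\sqrt3+\ri)/2$. A suitable multiple $g$ of the Weierstrass function of $2\Lambda$ defines, by stereographic projection, a conformal map $n:\C\to\mathbb S^2$ whose four branch values form a regular tetrahedron. Its branch points are the points of $\Lambda$. Replacing $n$ by $-n$ if needed, $(n,n)$ is a pair. Its potential is
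\[
V^0:=-2\re^{\varphi},\qquad \re^\varphi:=|n_x|^2=4|g'|^2/(1+|g|^2)^2 .
\]
Each symmetry of $\Lambda$ induces a conformal or anticonformal map of the sphere which permutes the four vertices, hence an isometry. So $V^0$ has the symmetries of $\Lambda$, and
\[
\check n=An,\qquad n(z+\gamma)=A_\gamma n(z)\quad(\gamma\in\Lambda),
\]
where $A$ is a reflection. In a suitable basis, the matrices $A_\gamma$ are diagonal, and their entries are the three non-trivial characters of $\Lambda/2\Lambda$. We denote the corresponding quasi-momenta by $M_1,M_2,M_3$.

Operators of this form can be solved at zero energy~\cite{MR,EK}. If $v$ is holomorphic, Liouville's equation $\varphi_{z\bar z}=-\frac12\re^\varphi$ shows that $\psi:=v'+\varphi_zv$ satisfies $\psi_{\bar z}=-\frac12\re^\varphi v$, hence $\Delta\psi=V^0\psi$. We say that $\psi$ has \emph{type} $+$, and that $\bar\psi$ has type $-$. Using $n_{zz}=\varphi_zn_z$ and $n_{z\bar z}=-\frac12\re^\varphi n$, one checks that
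\[
\theta:=-\ri(\psi n-2vn_z)\quad\text{satisfies}\quad\theta_y=n\psi_x-n_x\psi,\quad\theta_x=-(n\psi_y-n_y\psi).
\]
Therefore
\begin{equation}\label{eq:type}
\text{a solution $\psi$ of type $\pm$ has conjugate $\mp\ri\psi$.}
\end{equation}

\begin{lemma}\label{lem:tetra}
The Bloch fibres of $-\Delta+V^0$ have a kernel only at $M_1,M_2,M_3$ and $\pm(0,k_*)$, where $k_*:=4\pi/3$. At $M_j$, the eigenvalue $0$ is simple, and it is a non-degenerate extremum of its band. At $(0,k_*)$, the kernel has an orthonormal basis $\psi_1,\psi_2$, of types $+$ and $-$, with $\check\psi_j=\bar\psi_j$. Moreover, for some $c_0>0$,
\begin{equation}\label{eq:velocity}
\langle\bar\psi_j\nabla\psi_j\rangle=0,\qquad -2\langle\bar\psi_2\nabla\psi_1\rangle=c_0\,(1,-\ri).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Lambda$. By hexagonal symmetry and Legendre's relation, $\zeta(z+\gamma)=\zeta(z)+b\bar\gamma$ with $b:=2\pi/\sqrt3$. For $\alpha\notin\Lambda$, the Lam\'e function
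\[
v_\alpha(z):=\re^{\zeta(\alpha)z}\frac{\sigma(\alpha-z)}{\sigma(\alpha)\sigma(z)}=\frac1z+O(z)
\]
is $\Lambda$-periodic in $\alpha$, and has multipliers $\exp(\zeta(\alpha)\gamma-b\alpha\bar\gamma)$ in $z$. Since $g$ is even, $\varphi_z-1/z$ is $z$ times a smooth function near $0$. So $\psi_\alpha:=v_\alpha'+\varphi_zv_\alpha$ is a smooth non-zero Bloch solution. Its quasi-momentum runs through the closed analytic curve
\[
\cL:\qquad \xi=-\ri(\zeta(\alpha)-b\alpha),\quad k=\zeta(\alpha)+b\alpha ,
\]
which is invariant under the reciprocal lattice.

We apply Lemma~\ref{lem:roots} to a rectangular sublattice. As $\alpha\to0$, we have $\xi=-\ri k+O(1/k)$. So the translates of $\cL$ and of its complex conjugate contain all labelled roots, and by continuation all roots. These are generically simple. Hence the Fermi curve for $\Lambda$ is $\cL\cup\bar\cL$, with multiplicity one.

The real points are the zeros of $f(\alpha):=\zeta(\alpha)-b\bar\alpha$, that is, the critical points of the Green function of $\C/\Lambda$. Lin and Wang~\cite{LW} proved that the Green function of any flat torus has at most five critical points. By symmetry, they are here the three half-periods and $\pm1/\sqrt3$. These give the points $M_j$ and $\pm(0,k_*)$.

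The Jacobian of $f$ is $|\wp|^2-b^2$. It does not vanish at these points: $\wp(1/\sqrt3)=0$, while at the half-periods $|\wp|=4^{-1/3}\Gamma(\frac13)^6/(4\pi^2)>5>b$. Near each real point, let $h$ be the hermitian matrix of the fibre on its spectral subspace close to $0$. For real quasi-momenta, which we identify linearly with $\alpha$, $\det h$ is a non-vanishing multiple of $|f|^2$. So its quadratic part is definite, and $h$ has size one or two.

At $M_j$, time reversal makes the linear part of $h$ antisymmetric in a real basis. In size two, its determinant would be degenerate. This proves the claim on $M_j$.

Let $\psi_1$ be $\psi_{1/\sqrt3}$, normalised by $\langle|\psi_1|^2\rangle=1$, and let $\psi_2(z):=\pm\overline{\psi_1(-z)}$. Then $\check\psi_j=\bar\psi_j$. With $\omega:=\re^{2\ri\pi/3}$, we have $\psi_j(\omega z)=\omega^j\psi_j(z)$. This gives the orthogonality, and~\eqref{eq:velocity} for some $c_0\in\C$. This constant is real since $\check\psi_j=\bar\psi_j$, and it is non-zero since $\det h$ has a non-zero quadratic part. We choose the sign of $\psi_2$ so that $c_0>0$.
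\end{proof}

We set $\psi_3:=\ri\bar\psi_1$ and $\psi_4:=\ri\bar\psi_2$.

\subsection{Opening a gap at the points $M_j$}

\begin{lemma}\label{lem:twist}
For small $\kappa\ge0$, there are a lattice $\Lambda_\kappa$, generated by $\ri$ and $(a_\kappa+\ri)/2$ with $a_\kappa>0$, and a self-dual pair $(N,r)$ on $\R^2$, with
\[
N(z+\gamma)=\re^{\kappa\Im\gamma}A_\gamma N(z),\qquad r(z+\gamma)=\re^{2\kappa\Im\gamma}A_\gamma r(z)\qquad(\gamma\in\Lambda_\kappa\simeq\Lambda).
\]
They depend continuously on $\kappa$, in $C^\infty_{\rm loc}$, and equal $\Lambda$ and $(n,n)$ at $\kappa=0$. On a strip around $y=0$, the pair is $(n,n)$ up to a holomorphic change of variables, which also depends continuously on $\kappa$.
\end{lemma}

\begin{proof}
Let $\rho(y)$ be smooth, equal to $0$ near $y=0$ and to $\frac14$ near $y=\frac14$. For $0\le y\le\frac14$, set $r:=\re^{2\kappa\rho}n$. Let $r^*$ be the polar surface, defined by $r^*\cdot\rd r=0$ and $r^*\cdot r=1$. It equals $\re^{-2\kappa\rho}n$ where $\rho$ is locally constant, in particular near the branch points. For $-\frac14\le y\le0$, set $r(z):=Ar^*(\bar z)$. Extend $r$ to $\C$ by the stated rule, with $\gamma\in\Lambda$. The pieces agree near their common boundaries. Since polarity is an involution and $A_{\bar\gamma}=AA_\gamma A$, we have $A\check r=r^*$ everywhere.

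For small $\kappa$, the symmetric tensor $\rd r\cdot\rd r^*$ is positive off $\Lambda$, and is conformal to the flat metric near $\Lambda$. It defines a smooth conformal structure, invariant under $\Lambda$ and under $z\mapsto\bar z$. We uniformise it by the diffeomorphism of $\C$ which fixes $0$ and commutes with $z\mapsto z+\ri$. This map is continuous in $\kappa$, and it commutes with $z\mapsto\bar z$ by uniqueness. It turns $\Lambda$ into a lattice of the stated form.

In the new coordinates, $r_x\cdot r^*_y=r_y\cdot r^*_x=0$ and $r_x\cdot r^*_x=r_y\cdot r^*_y$. Hence $r_x=\mu\,r^*\times r^*_y$ and $r_y=-\mu\,r^*\times r^*_x$, with the same smooth function $\mu$. This function is constant near each branch point, and it is positive by continuity from $\kappa=0$. So $N:=\sqrt\mu\,r^*$ completes the pair. As $r$ determines $N$, the symmetries of $N$ follow from those of $r$.
\end{proof}

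The potential $V^\kappa$ of this pair is $\Lambda_\kappa$-periodic. On functions with quasi-momentum $k$ close to $\pm k_*$, we have $\int_{-\infty}^y=(1-\re^{-2(\kappa+\ri k)})^{-1}\int_{y-2}^y$ in the definition of $\cC$. So $\cC$ extends continuously to $\kappa=0$ on these functions, and~\eqref{eq:type} gives
\begin{equation}\label{eq:Cpsi}
\cC\psi_j=(-1)^j\,\ri\,\bar\psi_j,\qquad j=1,\dots,4\qquad(\kappa=0).
\end{equation}

\begin{lemma}\label{lem:Dirac}
For small $\kappa>0$, the Bloch fibres of $-\Delta+V^\kappa$ have a kernel only at two points $\pm(0,k_\kappa)$, where it is two-dimensional. The map $\kappa\mapsto k_\kappa$ is continuous, and tends to $k_*$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
It is enough to look near the five points of Lemma~\ref{lem:tetra}. Near $M_j$, the band function is even, so $\lambda(M_j+p)=\lambda(M_j)+Q(p)+O(|p|^4)$, with $Q$ uniformly definite. The $j$-th component of $N$ is a Bloch solution with $p=(0,-\ri\kappa)$. Hence $\lambda(M_j)=\kappa^2Q(0,1)+O(\kappa^4)$ has the sign of $Q$, and $\lambda$ has no real zero near $M_j$.

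At $(0,k)$ with $k$ near $k_*$, extend $\psi_1,\psi_2$ to an orthonormal basis $e_1,e_2$ of the spectral subspace close to $0$, smooth in $k$ and continuous in $\kappa$. Let $h$ be the matrix of the fibre, and let $C_{ij}:=\langle e_i\,\cC e_j\rangle$. At $(k_*,0)$ we have $C=\operatorname{diag}(-\ri,\ri)$ and $\partial_k(h_{12}+h_{21})=2c_0$. So the real function $h_{12}+h_{21}$ has a zero $k_\kappa$, continuous in $\kappa$.

By Lemma~\ref{lem:skew}, $h^TC$ is antisymmetric. Thus $h^T$ is a multiple of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)C^{-1}$, whose off-diagonal entries have a sum close to $-2\ri$. It follows that $h=0$ at $k_\kappa$. The differential of $h$ in both quasi-momenta is close to the conical one given by~\eqref{eq:velocity}. So $h$ is invertible at all other nearby points.
\end{proof}

By the intermediate value theorem, there are arbitrarily small $\kappa>0$ with $k_\kappa\in\pi\Q$. We only use such values. The basis $\psi_1,\dots,\psi_4$ is continued to these $\kappa$, and its elements are periodic for a rectangular sublattice of $\Lambda_\kappa$.

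\subsection{Local modifications}

\begin{lemma}\label{lem:bump}
There are an arbitrarily small domain $U\subset\{y>0\}$, arbitrarily close to the axis, and a smooth family of pairs $(N_t,r_t)$ on $U$, equal to $(n,n)$ for $t=0$ and near $\partial U$, with the following property. Let $W$ and $W^*$ be the derivatives at $t=0$ of the potentials of $(N_t,r_t)$ and of its dual. Then, at $\kappa=0$,
\[
m:=\int W\psi_1\psi_2\ne0,\qquad \int W\psi_1^2=\int W\psi_2^2=0,
\]
and $\int W^*\psi\psi'=-\int W\psi\psi'$ for all solutions $\psi,\psi'$ on $U$.
\end{lemma}

\begin{proof}
Let $p\notin\Lambda$, and let $w=\re^{s+\ri\vartheta}$ be a stereographic coordinate centred at $n(p)$, holomorphic in $z$. We take for $U$ a small disc $\{|w|<\delta\}$ around $p$. In this coordinate, the solutions of type $+$ are $v'-2\bar wv/(1+|w|^2)$. The choice $v=w^{l+1}$ gives
\[
f_l(s)\,\re^{\ri l\vartheta},\qquad f_l(s):=\re^{ls}(l-\tanh s),\qquad f_{-1}=-f_1 .
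\]
The modes $|l|\le1$ span the components of $n$. We expand
\[
\psi_1=\sum_{l\ge-1}\alpha_lf_l\re^{\ri l\vartheta},\qquad \psi_2=\sum_{l\ge-1}\beta_lf_l\re^{-\ri l\vartheta}.
\]
The coefficient $\alpha_2$ is proportional to $v'''(0)$, whose vanishing is invariant under M\"obius changes of $w$. Since $\psi_1$ is not $2\Lambda$-periodic, $v$ is not a quadratic polynomial. The same holds for $\psi_2$, so we can choose $p$ with $\alpha_2\beta_2\neq0$.

Modulo $f_0^2$ and $f_1^2$, the angular means of $\psi_1^2$ and $\psi_2^2$ vanish. That of $\psi_1\psi_2$ is $\sum_{l\ge2}\alpha_l\beta_lf_l^2$. This sum has exact order $|w|^4$, so it is not a combination of $f_0^2$ and $f_1^2$. Hence there is a real radial $W\in C_c^\infty(U\setminus\{p\})$, orthogonal to $f_0^2$ and $f_1^2$, with $m\neq0$. Here, radial refers to the density $W\rd x\rd y$ in the coordinate $w$.

For $l=0,1$, consider the Wronskian near $\partial U$ between $f_l$ and the regular solution of a perturbed radial equation. Its differential in a direction $W'$ is a non-zero multiple of $\int W'f_l^2$. By the implicit function theorem, there are radial perturbations $tW+O(t^2)$ for which both Wronskians vanish. The components of $n$ then extend from a neighbourhood of $\partial U$ to perturbed solutions $N_t$ on $U$. Integrating the Lelieuvre formulas gives $r_t$, equal to $n$ near $\partial U$, and $N_t\cdot r_t>0$ for small $t$.

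The dual potential is also radial. As $N_t^*=n$ near $\partial U$, we have $\int W^*f_l^2=0$ for $l=0,1$. For $l\ge2$, the regular perturbed solution equals $(f_l+b_l(t)f_{-l})\re^{\ri l\vartheta}$ near $\partial U$, where $b_l'(0)$ is a fixed non-zero multiple of $\int Wf_l^2$. The second term has type $-$. By~\eqref{eq:type}, the $l$-th angular mode of a conjugate equals $-\ri(f_l-b_l(t)f_{-l})\re^{\ri l\vartheta}$ near $\partial U$. It is a regular solution of the dual equation. Hence $\int W^*f_l^2=-\int Wf_l^2$ for all $l\geq0$, which is the last claim.
\end{proof}

We take $U$ inside the strip of Lemma~\ref{lem:twist}, so that this modification is available for all small $\kappa$. Let $\chi$ be a smooth switch as in Section~\ref{sec:first}, and set
\[
\nu(x,y):=c_0\big(\chi(x)+(1-\chi(x))\,\re^{\ri y}\big),\qquad\text{so that}\quad\check\nu=\bar\nu .
\]
Let $L$ be a large even integer with $k_\kappa L\in2\pi\Z$, and let $\eps:=2\pi/L$. For $\gamma\in\Lambda_\kappa$, we define
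\[
t_\gamma:=\eps\,\Re\Big(\frac{\sqrt3}{2m}\,\ri\,\nu(\eps\gamma)\,\re^{-2\ri k_\kappa\Im\gamma}\Big).
\]
In $U+\gamma$, we replace the pair of Lemma~\ref{lem:twist} by $(N_{t_\gamma},r_{t_\gamma})$, translated with the rule of that lemma. In the mirror image of $U+\gamma$, we use the pair dictated by self-duality. All these domains are disjoint. We obtain a self-dual pair to which Lemma~\ref{lem:skew} applies.

Its potential $V_\eps$ is smooth, real and $L$-periodic in $y$. For large $\mp x$, it equals the crystals $V_L$ and $V_R$ built in the same way from $\nu_L:=c_0$ and $\nu_R:=c_0\re^{\ri y}$. So $H_\eps:=-\Delta+V_\eps$ is a junction. Uniformly on $\R^2$, we have
\begin{equation}\label{eq:Veps}
\begin{split}
V_\eps-V^\kappa&=\sum_\gamma t_\gamma\big(W(z-\gamma)+W^*(\bar z-\gamma)\big)+O(\eps^2)\\
&=\eps\,\Re\big(\nu(\eps z)\,Y(z)\big)+O(\eps^2),
\end{split}
\end{equation}
where $Y$ is a periodic function independent of $\eps$.

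\subsection{The effective Dirac operator}
Reductions of the following kind are well known, see~\cite{DW}. Let $D^\kappa$ be the elliptic $4\times4$ system
\[
D^\kappa_{ij}:=-2\langle\bar\psi_i\nabla\psi_j\rangle\cdot\nabla+\tfrac12\nu\,\langle\bar\psi_iY\psi_j\rangle+\tfrac12\bar\nu\,\langle\bar\psi_i\bar Y\psi_j\rangle .
\]
Let $\Pi$ be the projection on frequencies at most $\eps^{-1/4}$, and set
\[
(I_\eps a)(z):=\eps\sum_j(\Pi a_j)(\eps z)\,\psi_j(z).
\]
For small $\eps$, we have $I_\eps^*I_\eps=\Pi$.

\begin{lemma}\label{lem:homog}
Fix $\kappa>0$. For $f$ continuous and vanishing at infinity,
\[
\|f(H_\eps/\eps)-I_\eps f(D^\kappa)I_\eps^*\|\to0\qquad\text{as }\eps\to0 .
\]
This holds on the plane, and on the cylinders of circumferences $L$ and $2\pi$. It also holds with $\nu_L$ or $\nu_R$ in place of $\nu$.
\end{lemma}

\begin{proof}
Take $f(\lambda)=(\lambda\pm\ri M)^{-1}$ with $M$ large, and first let $\nu=0$. We use the Bloch decomposition for a lattice of periods of $Y$ and of the $\psi_j$. On the fibres $|p|\le\eps^{3/4}$, first-order perturbation theory gives an error $O(\eps^{1/2})$. On the others, the spectrum is at distance at least $\eps^{3/4}/C$ from $0$ by Lemma~\ref{lem:Dirac}, so the error is $O(\eps^{1/4})$.

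Next, $I_\eps^*\,\nu(\eps\cdot)Y\,I_\eps=\Pi\,\nu\langle\bar\psi_iY\psi_j\rangle\,\Pi+o(1)$ in norm. Indeed, this is exact for small $\eps$ when $\nu$ has bounded frequencies, and $\nu$ is a uniform limit of such functions. By~\eqref{eq:Veps} and the Neumann series, the claim holds for our $f$. We use here that $1-\Pi$ times the resolvent of an elliptic system tends to $0$ in norm. The general case follows from the Stone--Weierstrass theorem.
\end{proof}

As $\kappa\to0$, the coefficients of $D^\kappa$ converge uniformly, so $D^\kappa\to D^0$ in the norm resolvent sense. Let us compute $D^0$. The characters $\re^{2\ri k_*\Im\gamma}$ and $\re^{4\ri k_*\Im\gamma}$ are non-trivial. By Lemma~\ref{lem:bump}, the perturbation therefore has a non-zero mean only against $\psi_1\psi_2$ and its complex conjugate. The cell has area $\sqrt3/2$, so the domains $U+\gamma$ contribute $\ri\nu/2$ to this mean. Their mirror images contribute $\ri\nu/2$ as well, since $\int W^*(\bar z)\psi_1\psi_2=-\bar m$ and $\check\nu=\bar\nu$. With~\eqref{eq:velocity}, and in the order $(a_1,a_3;a_2,a_4)$, we find
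\[
D^0=\begin{pmatrix}0&\cD^*\\ \cD&0\end{pmatrix},\qquad
\cD:=c_0\partial_x+J_\nu,\qquad J_\nu:=\begin{pmatrix}-\ri c_0\partial_y&\bar\nu\\ \nu&\ri c_0\partial_y\end{pmatrix}.
\]
This is the operator of Jackiw and Rossi~\cite{JR}, with one vortex per period. It also describes Kekul\'e distortions of graphene~\cite{HCM}. We introduce the bilinear form
\[
\beta^\kappa(a,a'):=\sum_{i,j}\langle\psi_i\,\cC\psi_j\rangle\int_\Omega a_i\,\check a'_j ,
\]
where $\cC$ is the operator of the unmodified pair.

\begin{lemma}\label{lem:odd}
For $\nu_L$ and $\nu_R$, the operator $D^0$ is invertible on the plane. For $\nu$, it is Fredholm on $\Omega$, its kernel has odd dimension, and $\beta^0$ is non-degenerate on this kernel.
\end{lemma}

\begin{proof}
In Fourier variables, the eigenvalues of $J_{s\nu_L}$ and $J_{s\nu_R}$ are respectively
\[
\pm c_0\sqrt{p^2+s^2}\qquad\text{and}\qquad -\tfrac12c_0\pm c_0\sqrt{(p+\tfrac12)^2+s^2}.
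\]
For $s=1$, they have modulus at least $c_0/2$. This proves the first claim. It also shows that $\cD$ is Fredholm for each quasi-momentum in $y$, so that its index does not depend on the quasi-momentum.

Up to a sign, this index is the spectral flow of a path joining the invertible limits $J_{\nu_L}$ and $J_{\nu_R}$, see~\cite{RS}. We choose $p\in\frac12+\Z$, and the path through $s=0$. There is a single crossing, on the right part, at $p=-\frac12$ and $s=\frac12$. It is simple and transversal. So the index is $\pm1$, and $\operatorname{Ker}D^0=\operatorname{Ker}\cD\oplus\operatorname{Ker}\cD^*$ has odd dimension.

The antiunitary involution $\Theta a:=\overline{\check a}$ commutes with $\cD$ and $\cD^*$. By~\eqref{eq:Cpsi}, the two kernels are orthogonal for $\beta^0$, and on each of them $\beta^0(\Theta a,a)=\mp\ri\|a\|^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:flat}}
Choose $\eta>0$ such that $0$ is the only point of the spectrum of $D^0$ on $\Omega$ in $[-2\eta,2\eta]$. By Lemma~\ref{lem:odd}, we can fix $\kappa>0$ so small that the following holds. The two bulk operators $D^\kappa$ are invertible. The points $\pm\eta$ are not in the spectrum of the junction operator $D^\kappa$ on $\Omega$. Its spectral subspace $\mathcal E$ for $(-\eta,\eta)$ has odd dimension, and $\beta^\kappa$ is non-degenerate on $\mathcal E$.

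We now take $\eps$ small. By Lemma~\ref{lem:homog}, $0$ lies in a gap of both crystals. On the cylinder of circumference $L$, let $P_\eps$ be the spectral projection of $H_\eps$ on $(-\eps\eta,\eps\eta)$, and let $\mathcal E_\eps$ be its range. By the same lemma, $\dim\mathcal E_\eps=\dim\mathcal E$, and $P_\eps I_\eps a-I_\eps a\to0$ in $L^2$ for $a\in\mathcal E$. Both terms are bounded in $H^2$, so the convergence holds in $H^1$.

The operator $\cC_\eps$ of the modified pair differs from $\cC$ by $O(\eps)$, as a map from $H^1$ to $L^2$. Up to the reflection, the kernel of $\cC$ is $O(\re^{-\kappa|y-y'|})$, so slowly varying amplitudes can be taken out of it, with an error $o(1)$. Therefore
\[
\int(P_\eps I_\eps a)\ \cC_\eps(P_\eps I_\eps a')\longrightarrow\beta^\kappa(a,a'),\qquad a,a'\in\mathcal E .
\]
We fix $\eps$ so that $\beta(u,u'):=\int u\,\cC_\eps u'$ is non-degenerate on $\mathcal E_\eps$. By continuity, $\beta$ is still non-degenerate on the corresponding subspace $\mathcal E_\eps(k)$ with quasi-momentum $k$, for all small real $k$.

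By Lemma~\ref{lem:skew}, the form $(u,u')\mapsto\beta(H_\eps u,u')$ is alternating. Since $\mathcal E_\eps(k)$ has odd dimension, this form has a null vector $u\ne0$. As $H_\eps u\in\mathcal E_\eps(k)$ and $\beta$ is non-degenerate, we get $H_\eps u=0$.

So $H_\eps(k)$ has a kernel for all $k$ in an interval. This analytic family is Fredholm for all real $k$, because $0$ is in a gap of both crystals. It therefore has a kernel for all $k\in\R$. \qed

\subsection{Concluding remarks}
By Theorem~\ref{th:main}, the two crystals that we constructed have different and symmetric Fermi curves at zero energy. So the symmetric case in (ii) cannot be removed. We do not classify the symmetric pairs which carry a flat band. In particular, our results do not decide the case of a mirror-symmetric crystal facing the vacuum, as in~\cite{FW}. They are also restricted to dimension two, where the discs of Lemma~\ref{lem:roots} separate.

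\end{document}
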